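\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\dd{\,\mathrm{d}}
\newcommand\norm[1]{\lVert #1\rVert}
\newcommand\inner[1]{\langle #1\rangle}
\newcommand\Op{\operatorname{Op}_h}
\newcommand\supp{\operatorname{supp}}
\newcommand\e{\mathbf e}
\newcommand\one{\mathbf 1}

\begin{document}
\title{Average growth of the off-diagonal spectral function and the conjecture of Lapointe, Polterovich and Safarov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

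\begin{abstract}
Lapointe, Polterovich and Safarov conjectured that the spectral function $S_\lambda(x,y)$ of a closed Riemannian $n$-manifold has size $\lambda^{(n-1)/2}$ on average in $\lambda$, for every $x$ and almost every $y$. We disprove this with a smooth metric on the $n$-torus, for each $n\geq6$. We also show that the conjecture fails only narrowly. On every closed manifold, the mean square exceeds the conjectured size by at most a factor $(\log\log\lambda)^{1+\epsilon}$, and the conjecture holds in logarithmic mean, with an almost periodic expansion over the geodesics from $x$ to $y$. It holds in its original form if the geodesic flow expands at a slightly subexponential rate.
\end{abstract}

\section{Introduction and main results}

Let $(M,g)$ be a closed, connected, smooth Riemannian manifold of dimension $n\geq2$. Put $P=\sqrt{-\Delta}$, and let $\{e_j\}$ be a real orthonormal basis of $L^2(M)$ with $Pe_j=\lambda_je_j$. The spectral function and its rescaled version are
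\[
S_\lambda(x,y)=\sum_{\lambda_j\leq\lambda}e_j(x)e_j(y)\quad\text{and}\quad \widetilde S_\lambda(x,y)=\lambda^{-\frac{n-1}2}S_\lambda(x,y).
\]
We are interested in their size as functions of $\lambda$, for fixed $x\neq y$. We measure it with the Besicovitch seminorms and a logarithmic variant,
\[
\norm{f}_{B^p}^p=\limsup_{\Lambda\to\infty}\frac1\Lambda\int_1^\Lambda|f|^p\dd\lambda,\qquad
\norm{f}_{\log}^2=\limsup_{\Lambda\to\infty}\frac1{\log\Lambda}\int_1^\Lambda|f|^2\frac{\mathrm d\lambda}\lambda .
\]
The general bound off the diagonal is $S_\lambda=\mathcal O(\lambda^{n-1})$ \cite{Hormander}, whereas the Euclidean kernel oscillates with amplitude $\lambda^{(n-1)/2}$. Lapointe, Polterovich and Safarov \cite{LPS} proved that the Euclidean size is correct in $L^2$ average over $y$, away from $x$. They conjectured that it is also the typical size in $\lambda$, in the sense that
\begin{equation}\label{conj}
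\norm{\widetilde S(x,y)}_{B^p}<\infty\quad\text{for every $x\in M$ and almost every $y\in M$.}
\end{equation}
On round spheres and on the square two-torus they proved more, namely that $\widetilde S(x,y)$ is $B^2$-almost periodic \cite[Section 3]{LPS}. Our first theorem refutes \eqref{conj} in its weakest form $p=1$, and hence for all $p\geq1$.

\begin{theorem}[Failure of the conjecture]\label{thm:counter}
For every $n\geq6$ there are a smooth Riemannian metric on the $n$-torus and a point $x$ such that $\norm{\widetilde S(x,y)}_{B^1}=\infty$ for all $y$ in a set of positive measure.
\end{theorem}

To state what is true in general, let $\gamma_\theta(t)=\exp_x(t\theta)$ for $\theta\in S^{n-1}\subset T_xM$. For a geodesic $\gamma$ from $x$ to $y$, let $\ell_\gamma$ be its length and $m_\gamma$ its Morse index. Let $J_\gamma$ be the absolute value of the Jacobian of $(t,\theta)\mapsto\gamma_\theta(t)$ at the corresponding point. By Sard's theorem, almost every $y$ has $J_\gamma\neq0$ for all $\gamma$, and then the sum
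\[
Q_T(\lambda)=\frac2{(2\pi)^{\frac{n+1}2}}\sum_{\ell_\gamma\leq T}\frac{\sin(\lambda\ell_\gamma-\vartheta_\gamma)}{\ell_\gamma\sqrt{J_\gamma}},\qquad \vartheta_\gamma=\frac{(n-1)\pi}4+\frac{\pi m_\gamma}2,
\]
is finite. We write $G^t$ for the geodesic flow on the unit cosphere bundle.

\begin{theorem}[Average growth on all closed manifolds]\label{thm:main}
For every $M$, every $x\in M$ and almost every $y\in M$, the following hold.
\begin{enumerate}
\item[(i)] We have $\norm{\widetilde S(x,y)-Q_T}_{\log}\to0$ as $T\to\infty$, and
\[
\lim_{\Lambda\to\infty}\frac1{\log\Lambda}\int_1^\Lambda|\widetilde S_\lambda(x,y)|^2\frac{\mathrm d\lambda}\lambda=\frac2{(2\pi)^{n+1}}\sum_\gamma\frac1{\ell_\gamma^2J_\gamma}<\infty .
\]
\item[(ii)] For every $\epsilon>0$,
\[
\frac1\Lambda\int_1^\Lambda|\widetilde S_\lambda(x,y)|^2\dd\lambda=o\bigl((\log\log\Lambda)^{1+\epsilon}\bigr).
\]
\item[(iii)] Suppose that $\log\norm{\mathrm dG^t}_\infty=\mathcal O\bigl(t/(\log t)^{1+\delta}\bigr)$ as $t\to\infty$, for some $\delta>0$. Then $\norm{\widetilde S(x,y)-Q_T}_{B^2}\to0$ as $T\to\infty$. In particular, $\widetilde S(x,y)$ is $B^2$-almost periodic and \eqref{conj} holds with $p=2$.
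\end{enumerate}
\end{theorem}

\begin{remark*}[On the hypotheses]
Part (iii) applies to flat manifolds, Zoll manifolds and symmetric spaces of compact type, where Jacobi fields grow at most linearly. On any closed manifold $\log\norm{\mathrm dG^t}_\infty=\mathcal O(t)$. So Theorem~\ref{thm:counter} shows that the logarithm in (iii) cannot be omitted, and that the right side of (ii) cannot be replaced by $\mathcal O(1)$.
\end{remark*}

\begin{remark*}[What is not settled]
We do not decide \eqref{conj} in dimensions $2\leq n\leq5$, nor its variant in which a null set of points $x$ is also discarded. We do not claim that the rate in (ii) is attained.
\end{remark*}

\textit{Proof strategy.} We start from the $L^2$ method of Carvalho Corso \cite[Theorem 1.5]{Corso}. There the spectral function is replaced by a smoothed version, which the wave kernel computes, and the error is estimated in $L^2$ by orthogonality instead of pointwise. Only times of order one enter that $L^2$ estimate. We apply Plancherel's theorem in $\lambda$ as well, which makes long times useful: the times beyond $T$ contribute $\mathcal O(1/T)$ to the mean square in $(\lambda,y)$.

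For the times below $T$ we need information at almost every point. Fix a real $\chi\in C_c^\infty((\frac14,8))$ with $\chi=1$ on $[\frac12,4]$, and set
\[
U_h(t)=h^{n/2}\mathrm e^{-itP}\chi(hP)\delta_x,\qquad D(T)=(2+T)\sup_{|t|\leq T+2}\norm{\mathrm dG^t}_\infty .
\]
Then $\norm{U_h(t)}\lesssim1$. The next result says that the density of $U_h$ is classical up to a small multiple of the Ehrenfest time.

\begin{theorem}[Density of the wave kernel]\label{thm:density}
There are $\epsilon_0,c,c_\chi>0$ with the following property. Suppose that $D(T)\leq h^{-\epsilon_0}$, and let $w\in C_c^\infty((1,T))$ satisfy $0\leq w\leq1$ and $|w'|\lesssim1$. Then, for all $y$ outside a set of measure $\mathcal O(h^c)$,
\[
\Bigl|\int w(t)|U_h(t,y)|^2\dd t-c_\chi\sum_\gamma\frac{w(\ell_\gamma)}{J_\gamma}\Bigr|\leq h^c .
\]
\end{theorem}

At frequency $2^k$ this controls the times up to a multiple of $k$, and leaves an error of size $1/k$ in $L^1(M)$. The series $\sum1/k$ only just diverges, and Theorem~\ref{thm:main} follows.

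The counterexample exploits this divergence. It requires waves that concentrate at times of order $k$, on small sets that move with $k$. For a Schwartz function $\zeta$, put
\begin{equation}\label{eq:K}
K_\mu(t)=\mu^{-\frac{n-1}2}\mathrm e^{-it(P-\mu)}\zeta(P-\mu)\delta_x .
\end{equation}

\begin{theorem}[Concentration at logarithmic times]\label{thm:conc}
Let $n\geq6$. There are a smooth metric on the $n$-torus $M$, a point $x$, a Schwartz function $\zeta$ and constants $c,C>0$ with the following property. For every $\epsilon>0$ and every measurable $B\subset M$ there are $\Lambda\geq2$, an interval $I\subset(0,C\log\Lambda)$ and functions $m_t\geq0$ on $M$ such that, for all $t\in I$ and $\mu\in[\Lambda,2\Lambda]$,
\[
\int_M|K_\mu(t)|\,m_t\geq c,\qquad \int_Mm_t\leq\frac\epsilon{\log\Lambda},\qquad \frac1{|I|}\int_I\int_Bm_{t}^2\dd y\dd t\leq C|B|^{1/2}.
\]
\end{theorem}

In our metric, a lens directs part of the wave from $x$ into a hyperbolic trap. Diffraction releases it after a time proportional to $\log\Lambda$. While the wave is trapped, an auxiliary flow compresses it in one direction and carries it to a place that depends on $\log\Lambda$. After the release this flow stops, and a parabolic trap keeps the wave spread out, on time average, in the other directions. As in \cite{Corso}, we build solutions on a covering space and sum over their images.

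\textit{Related works.} By Fubini's theorem, the $L^2$ bound of \cite{LPS} gives Theorem~\ref{thm:main}(ii) with $(\log\Lambda)^{1+\epsilon}$ in place of $(\log\log\Lambda)^{1+\epsilon}$. We know of no better general bound for these averages. Dimakis \cite{Dimakis} recently proved that $S_\lambda(x,y)=\mathcal O(\lambda^{n/2}(\log\lambda)^{3/2+\epsilon})$ for every $x$ and almost every $y$. That estimate needs no averaging, but it exceeds the conjectured size by $\lambda^{1/2}$. Lower bounds were obtained by Jakobson and Polterovich \cite{JP}, and pointwise remainders under dynamical assumptions by Canzani and Hanin \cite{CH}. Expansions like $Q_T$ have a model in lattice point problems \cite{HB}.

Several of our tools are classical. Egorov's theorem for logarithmic times is treated in \cite{BR}, and the passage through a hyperbolic point in \cite{CP}. Realizing a vector field on an invariant Lagrangian graph is an idea of Ma\~n\'e \cite{Mane}. Our auxiliary flow is built by the method of Anosov and Katok \cite{AK}, in the spirit of Chacon's example \cite{Chacon} in $L^1$ ergodic theory.

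\textit{Structure of the paper.} Section~\ref{sec:ehrenfest} proves Theorem~\ref{thm:density}, and Section~\ref{sec:torus} proves Theorem~\ref{thm:conc}. The two main theorems are deduced in Section~\ref{sec:averages}. Appendix~\ref{app:circle} constructs the circle diffeomorphism behind the auxiliary flow. Appendix~\ref{app:wave} states the standard results that we quote.

\subsection*{Notation}

We use $\widehat f(t)=\int f(s)\mathrm e^{-its}\dd s$ and $D_s=-i\partial_s$. Norms without a subscript are $L^2$ norms, and $|B|$ is the measure of $B$. We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of the asymptotic parameters, and $a\asymp b$ if also $b\lesssim a$. The value of $C$ may change between occurrences.

\section{Wave kernel up to the Ehrenfest time}\label{sec:ehrenfest}

The proof of Theorem~\ref{thm:density} uses no long-time parametrix. It rests on two consequences of Egorov's theorem.

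\begin{lemma}[Weak asymptotics and tangential derivatives]\label{lem:egorov}
There are $N,C,c_\chi>0$ such that, for $0<h\leq1$, $0\leq t\leq T$ and $\psi\in C^\infty(M)$,
\begin{equation}\label{eq:weak}
\Bigl|\int_M\psi|U_h(t)|^2-c_\chi\int_{S^{n-1}}\psi(\gamma_\theta(t))\dd\theta\Bigr|\lesssim hD(T)^C\norm{\psi}_{C^N}.
\end{equation}
Suppose also that $\ell$ is smooth near $\supp\psi$, and that $\nabla\ell(\gamma_\theta(t))=\dot\gamma_\theta(t)$ whenever $\gamma_\theta(t)\in\supp\psi$. Then
\begin{equation}\label{eq:tangential}
\norm{\psi\,(\nabla+\nabla\ell\,\partial_t)U_h(t)}\lesssim D(T)^C\bigl(\norm\psi_{C^N}+\norm{\psi\nabla\ell}_{C^N}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Extend $G^t$ homogeneously to $T^*M\setminus0$. Write it as a composition of $\mathcal O(1+T)$ maps $G^s$ with $|s|\leq1$. By the chain rule, a derivative of order $k\geq2$ is a sum of $\mathcal O(1+T)$ terms, each bounded by a product of lower order derivatives of the flow. By induction,
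\begin{equation}\label{eq:flow}
\norm{G^t}_{C^k(\{1/8\leq|\xi|\leq16\})}\lesssim_kD(T)^{C_k}\quad\text{for }|t|\leq T+2 .
\end{equation}
Let $b$ be supported in this shell.Differentiate $\mathrm e^{i(t-s)P}\Op(b\circ G^s)\mathrm e^{-i(t-s)P}$ in $s$, and use \eqref{eq:commutator} and \eqref{eq:flow}. This gives
\[
\mathrm e^{itP}\Op(b)\mathrm e^{-itP}=\Op(b\circ G^t)+\mathcal O\bigl(hD(T)^C\norm b_{C^N}\bigr)
\]
in operator norm. By \eqref{eq:delta}, and with errors of the same size,
\[
\inner{\Op(b)U_h(t),U_h(t)}=\frac1{(2\pi)^n}\int b(G^t(x,\xi))\chi(|\xi|)^2\dd\xi,
\]
and $\Op(b)U_h(t)=0$ if $b$ vanishes on $G^t(T_x^*M\setminus0)$.

Take $\tilde\chi\in C_c^\infty((\frac18,16))$ equal to $1$ on $\supp\chi$, so that $U_h=\tilde\chi(hP)U_h$. The choice $b=\psi\tilde\chi(|\xi|)$ gives \eqref{eq:weak}. Since $\partial_tU_h=-iPU_h$, the function in \eqref{eq:tangential} is $i/h$ times an operator with principal symbol $\psi\,(\xi-|\xi|\mathrm d\ell)\tilde\chi(|\xi|)$ applied to $U_h(t)$. This symbol vanishes on $G^t(T_x^*M\setminus0)$ by assumption, which gives \eqref{eq:tangential}.
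\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Put $R=h^{-\epsilon_0}$. We may assume that $h$ is small. All exponents $C$ below are independent of $\epsilon_0$. Let $E(t,\theta)=\gamma_\theta(t)$ on $X=[\frac12,T+1]\times S^{n-1}$, and let $J$ be the absolute value of its Jacobian. Then $|X|\lesssim R$ and $\norm E_{C^k}\leq R^{C_k}$.

\emph{Step 1: removing caustics.} Cover $\mathcal C=\{J\leq R^{-2}\}$ by $\mathcal O(Rr^{-n})$ balls of radius $r$ centred in $\mathcal C$. In normal coordinates, the image of each ball lies within $R^Cr^2$ of an ellipsoid with semi-axes at most $R^Cr$ and volume $\mathcal O(R^{-2}r^n)$. Hence the $2r^2$-neighbourhood of $E(\mathcal C)$ has measure $\mathcal O(R(R^{-2}+R^Cr))$. We take for $r$ a negative power of $R$ for which this is $\mathcal O(R^{-1})$, and we discard this neighbourhood.

\emph{Step 2: separating the arrival times.} Cover the remaining set by at most $R^C$ balls $B(y_1,r^2/2)$ centred in it, and consider one ball $B_1=B(y_1,r^2)$. On $E^{-1}(B_1)$ we have $\norm{\mathrm dE^{-1}}\leq R^C$. By path lifting, each preimage with $1\leq t\leq T$ lies on a smooth branch $(\ell_i,\theta_i):B_1\to X$ of $E^{-1}$. Indeed, the Gauss lemma gives $\nabla\ell_i=\dot\gamma_{\theta_i}(\ell_i)$, so $|\nabla\ell_i|=1$ and the lifts stay in $X$. The branches have $C^k$ norms at most $R^{C_k}$. By the inverse function theorem they are $R^{-C}$-separated, so there are at most $R^C$ of them.

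The flow run backwards recovers $\theta_i$ from $\ell_i$ and $\nabla\ell_i$, with Lipschitz constant $R^C$. Therefore
\[
|\ell_i-\ell_{i'}|+|\nabla(\ell_i-\ell_{i'})|\geq R^{-C}\quad\text{on $B_1$, for }i\neq i'.
\]
Together with the $C^2$ bound, this shows that $\{|\ell_i-\ell_{i'}|\leq\delta\}$ has measure at most $R^C\delta$. We take for $\delta\leq r^2$ a negative power of $R$ such that these sets, over all pairs and all balls, have total measure $\mathcal O(R^{-1})$. We discard them too.

\emph{Step 3: comparing the densities.} Cover what is left by at most $R^C$ balls $B=B(y_0,\delta/100)$ centred in it. Each $y_0$ lies in some $B(y_1,r^2/2)$, and the corresponding lengths $\ell_i(y_0)$ are $\delta$-separated. Choose cutoffs $0\leq\chi_i\leq1$ with $|\chi_i'|\lesssim1/\delta$, equal to $1$ for $|t-\ell_i(y_0)|\leq\delta/8$ and to $0$ for $|t-\ell_i(y_0)|\geq\delta/4$. Put $w_i=w\chi_i$.

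For $t\in\supp(w-\sum w_i)$, no point $\gamma_\theta(t)$ lies in $3B$. By \eqref{eq:weak}, these times contribute $\mathcal O(hR^C)$ to the density in $L^1(B)$. For $t\in\supp w_i$, only the $i$-th branch meets $3B$. The function $d_i=\int w_i|U_h|^2\dd t$ satisfies
\[
\nabla d_i=\int w_i(\nabla+\nabla\ell_i\,\partial_t)|U_h|^2\dd t+\nabla\ell_i\int w_i'|U_h|^2\dd t .
\]
So $\norm{\nabla d_i}_{L^1(2B)}\leq R^C$ by \eqref{eq:tangential}. The same bound holds for $d_i^{\rm cl}=c_\chi w(\ell_i)/J(\ell_i,\theta_i)$. Moreover, \eqref{eq:weak} and a change of variables give
\[
\Bigl|\int\psi\,(d_i-d_i^{\rm cl})\Bigr|\leq hR^C\norm\psi_{C^N}\quad\text{for }\psi\in C_c^\infty(2B).
\]
Mollifying at the scale $\varsigma=h^{1/(N+n+1)}$, which is much smaller than $\delta$ if $\epsilon_0$ is small, we obtain
\[
\norm{d_i-d_i^{\rm cl}}_{L^1(B)}\leq R^C(\varsigma+h\varsigma^{-N-n})=2R^C\varsigma .
\]
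We sum over $i$ and $B$, and choose $\epsilon_0$ so small that the sum is $\mathcal O(\varsigma^{1/2})$. Chebyshev's inequality completes the proof.
\end{proof}

\section{Wave kernel on a trapping torus}\label{sec:torus}

In this section we prove Theorem~\ref{thm:conc}. The lower bound for $K_\mu$ comes from pairing it with explicit approximate solutions.

\subsection{The metric}

Let $f$ be the diffeomorphism of $\T=\R/\Z$ given by Lemma~\ref{lem:circle}. Its mapping torus is $\R\times\T$ modulo $(\varsigma+1,\theta)\sim(\varsigma,f(\theta))$, and it carries the vector field $Y=\partial_\varsigma$. Let $Z$ be the product of this mapping torus with $\T^{n-6}$. We identify $Z$ with a flat torus and put
\[
M=(\R/2\pi\Z)_s\times(\R/2\pi\Z)^3_z\times Z_u ,
\]
with dual variables $(\sigma,p,q)$.

Set $\kappa=1/10$. Choose a smooth periodic function $F$ with values in $\R^3$ and $|F|\leq1/4$ such that
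\[
F(s)=\sqrt2\kappa\,(0,0,s)\ \text{ on }[-1,1],\qquad F(s)=\sqrt2\kappa\,(-\cos s,-\sin s,1)\ \text{ on }[\tfrac32,3].
\]
On $[1,\frac32]$ we require $F(s)$ to be a convex combination of these two expressions. Choose also a smooth periodic $\vartheta$ with $0\leq\vartheta\leq a$, equal to $a$ on $[-1,1]$ and to $0$ on $[\frac32,3]$. We take $a>0$ so small that $\sqrt2a|Y|\leq1/4$ and that the flow of $aY$ has $C^3$ norm $\mathcal O(\mathrm e^{\kappa t/20})$. The model metric $g_0$ is dual to the positive definite form
\begin{equation}\label{eq:metric}
\sigma^2-2\sigma F(s)\cdot p+|p|^2+2\sqrt2\,\vartheta(s)\,p_3\,Y(u)\cdot q+|q|^2 .
\end{equation}

We pass to the cover on which $z=(z',z_3)\in\R^3$ and $s\in(-1,3)$. For $z'\neq0$, let $\omega=\arg z'$ and $\e(\omega)=(\cos\omega,\sin\omega,1)/\sqrt2$. Define
\[
\varphi_-=\frac{|z'|+z_3}{\sqrt2},\qquad \tilde z=z+2\int_0^sF,\qquad \varphi_+=\frac{|\tilde z'|+\tilde z_3}{\sqrt2}.
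\]
In the coordinates $(s,\tilde z,u)$, the form \eqref{eq:metric} is the same except that $F$ is replaced by $-F$. Hence $|\mathrm d\varphi_\pm|=1$, and the gradient flows are
\begin{align}
\nabla\varphi_-:&\quad\dot s=-F(s)\cdot\e(\omega),&&\dot z=\e(\omega),&&\dot u=\vartheta(s)Y,\label{eq:in}\\
\nabla\varphi_+:&\quad\dot s=F(s)\cdot\e(\omega),&&\dot{\tilde z}=\e(\omega),&&\dot u=\vartheta(s)Y.\label{eq:out}
\end{align}
In \eqref{eq:out}, $\omega$ denotes $\arg\tilde z'$. The angle $\omega$ is constant along both flows, and we only use $\omega\in[2,\frac52]$. The function $F(s)\cdot\e(\omega)$ equals $\kappa s$ on $[-1,1]$, is positive on $(0,\omega)$, and equals $\kappa(1-\cos(s-\omega))$ on $[\frac32,3]$. Its simple zero $s=0$ is the hyperbolic trap, and its double zero $s=\omega$ is the parabolic trap.

It remains to insert the lens. Let $y_*$ be a point with $s=-\frac12$, $|z'|=1$ and $\omega=\frac94$. Let $\gamma$ be the orbit of \eqref{eq:in} with $\gamma(0)=y_*$. Put $x=\gamma(-t_0)$, where $t_0<1/10$ is less than half the injectivity radius of $g_0$. The functions $d_{g_0}(x,\cdot)$ and $\varphi_--\varphi_-(x)$ have the same values and differentials along $\gamma((-t_0,0])$. Interpolating between them with a cutoff, we obtain a function $\varphi$ which equals the former near the first third of this arc and the latter near the last third. It satisfies $|\mathrm d\varphi|_{g_0}=1$ on the arc. We set
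\[
g=\bigl(1+\chi_1(|\mathrm d\varphi|^2_{g_0}-1)\bigr)g_0 ,
\]
where $\chi_1$ is a cutoff to a small neighbourhood of the middle third. Then $|\mathrm d\varphi|_g=1$ near $\gamma((-t_0,0])$, and $\gamma$ is a gradient line of $\varphi$. Moreover $g\geq g_0/2$, and $g=g_0$ outside a compact subset of $\{-1<s<-\frac12\}$ which does not contain $x$. This is the metric of Theorem~\ref{thm:conc}.

We identify $L^2(M,\mathrm{vol}_g)$ with $L^2(M,\mathrm dy)$, where $\mathrm dy=\mathrm ds\dd z\dd u$, by multiplying with the square root of the density. This changes $K_\mu$ by a smooth positive factor. It gives $P^2=-\partial_ig^{ij}\partial_j+W$ with $W$ smooth.

Fix a small $t'>0$, so that $g=g_0$ and $\varphi=d_g(x,\cdot)$ on the punctured ball of radius $2t'$ about $x$, near $\gamma$. Fix an even Schwartz function $\zeta$ with $\widehat\zeta\geq0$, $\widehat\zeta(0)=1$ and $\supp\widehat\zeta\subset(-t'/2,t'/2)$. From now on $\mu\in[\Lambda,2\Lambda]$, and $o(1)$ refers to $\Lambda\to\infty$, uniformly in $\mu$. We abbreviate
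\[
K(t)=K_\mu(t+t_0),\qquad\mathcal L=i\partial_t-\frac{P^2-\mu^2}{2\mu}.
\]
We say that $A(t)$ is \emph{transported} by a vector field $X$ if $\partial_tA+XA+\frac12(\operatorname{div}X)A=0$. In that case $|A(t)|^2\mathrm dy$ is the push-forward of $|A(0)|^2\mathrm dy$ under the flow of $X$.

\begin{lemma}[Pairing with approximate solutions]\label{lem:pair}
We have $\norm{K(t)}\lesssim1$, and for every smooth $v$,
\[
\Bigl|\frac{\mathrm d}{\mathrm dt}\inner{K(t),v(t)}\Bigr|\lesssim\norm{\mathcal Lv(t)}+\mu^{-1}\norm{v(t)} .
\]
If $|\mathrm d\phi|=1$ near $\supp A$ and $A$ is transported by $\nabla\phi$, then $\mathcal L(\mathrm e^{i\mu\phi}A)=-\mathrm e^{i\mu\phi}P^2A/(2\mu)$.
\end{lemma}

\begin{proof}
We have $\mathcal LK=-(P-\mu)^2K/(2\mu)$. By \eqref{eq:weyl}, both $\norm K$ and $\norm{(P-\mu)^2K}$ are bounded. The inequality follows because $P^2$ is symmetric. The last identity is a direct computation.
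\end{proof}

A compactly supported function on the cover is regarded as a function on $M$ by summing over its images under $2\pi\Z^3$. All our supports at time $t$ have diameter $\mathcal O(1+t)$, so this costs at most a power of $1+t$ in $L^2$ estimates.

\subsection{Passage through the hyperbolic trap}

By \eqref{eq:parametrix}, near $\gamma(t'-t_0)$ the function $K(t'-t_0)$ equals a nonzero constant times $\mathrm e^{i\mu\varphi}$ times a positive amplitude, up to $\mathcal O(1/\mu)$. Choose nonnegative, nonzero bump functions $b_0(s)$, $\alpha(z)$, $\psi(u)$ whose product has small support around $y_*$. Transport this product backwards by $\nabla\varphi$ and apply Lemma~\ref{lem:pair}. We find $c_0>0$ such that, for large $\Lambda$,
\begin{equation}\label{eq:start}
|\inner{K(0),\mathrm e^{i\mu\varphi_-}b_0\alpha\psi}|\geq4c_0 .
\end{equation}
The ball of radius $2t_0$ about $x$ lies in $\{-1<s<0\}$. So \eqref{eq:parametrix} also gives
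\begin{equation}\label{eq:zero}
K(0)=\mathcal O(1/\mu)\quad\text{on }\{0\leq s\leq1\}.
\end{equation}

Let $\alpha(t,z)$ and $\psi(t,u)$ be the transports of $\alpha$ by $\e(\omega)$ and of $\psi$ by $aY$. On the support of $\alpha(t)$ we have $|z'|=t/\sqrt2+\mathcal O(1)$ and $z_3=t/\sqrt2+\mathcal O(1)$. For $t\leq\kappa^{-1}\log\Lambda$,
\begin{equation}\label{eq:ampl}
\norm{\alpha(t)}_{C^2}\lesssim(1+t)^{-1/2},\qquad\norm{\psi(t)}_{C^2}\lesssim\Lambda^{1/4}.
\end{equation}

\begin{proposition}[Release of the wave]\label{prop:release}
There are $\delta\in(0,1)$ and $b$ with $\widehat b\in C_c^\infty((0,\infty))$ such that the following holds for large $\Lambda$. Define $\tau$ by $\mathrm e^{\kappa\tau}=\delta\Lambda$. For each $\mu\in[\Lambda,2\Lambda]$ there is $\varpi\in[\kappa/\delta,5\kappa/\delta]$ such that
\[
A_0=\varpi^{1/2}\,\widehat b(\varpi s)\,\alpha(\tau,z)\psi(\tau,u)
\]
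is supported in $\{0<s<\frac14\}$ and satisfies $|\inner{K(\tau),\mathrm e^{i\mu\varphi_+}A_0}|\geq\frac32c_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a separated solution.} Let $V(t,z)$ be the sum over images of $\mathrm e^{i\mu\varphi_-}\alpha(t,z)$. It solves $i\partial_tV=(D_z^2-\mu^2)V/(2\mu)$ on the flat three-torus up to an error $\mathcal O((1+t)^C/\mu)$. By unitarity, $\norm{V(t)}=\norm\alpha+o(1)$ for $t\leq\tau$. The same argument with $D_{z_3}\alpha$ in place of $\alpha$ gives $\norm{(D_{z_3}-\mu/\sqrt2)V(t)}\lesssim1$.

Put $\mathcal D=(sD_s+D_ss)/2$. For a Schwartz function $b$, the solution of $i\partial_t\beta=(D_s^2/(2\mu)-\kappa\mathcal D)\beta$ on $\R$ with $\beta(0)=b$ is
\begin{equation}\label{eq:beta}
\beta(t,s)=\mathrm e^{\kappa t/2}\bigl(\mathrm e^{-i\Theta D^2}b\bigr)(\mathrm e^{\kappa t}s),\qquad\Theta=\Theta(t)=\frac{\mathrm e^{2\kappa t}-1}{4\kappa\mu}.
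\end{equation}
Since $\mathrm e^{i\Theta D^2}s\,\mathrm e^{-i\Theta D^2}=s+2\Theta D$, we have
\begin{equation}\label{eq:moments}
\norm{s\beta}+\mu^{-1}\norm{D_s\beta}\lesssim_b\mathrm e^{-\kappa t}+\mathrm e^{\kappa t}/\mu .
\end{equation}
Take $\chi_0\in C_c^\infty((-\frac12,\frac12))$ equal to $1$ on $[-\frac14,\frac14]$, and set $v_b(t)=\chi_0\beta(t)V(t)\psi(t)$. With $\mathcal Y=(Y\cdot D_u+D_u\cdot Y)/2$, on $\{|s|<\frac12\}$ we have
\begin{align*}
\frac{P^2-\mu^2}{2\mu}={}&\frac{D_z^2-\mu^2}{2\mu}+\Bigl(\frac{D_s^2}{2\mu}-\kappa\mathcal D\Bigr)+a\mathcal Y\\
&+\frac{\sqrt2}\mu\Bigl(D_{z_3}-\frac\mu{\sqrt2}\Bigr)(a\mathcal Y-\kappa\mathcal D)+\frac{D_u^2+W}{2\mu}.
\end{align*}
The first line generates the evolutions of $V$, $\beta$ and $\psi$. The second line and the commutator with $\chi_0$ are controlled by \eqref{eq:ampl} and \eqref{eq:moments}. Thus $\norm{\mathcal Lv_b}\lesssim_b\mathrm e^{-\kappa t}+\mathrm e^{\kappa t}/\mu+\Lambda^{-1/2}$ for $0\leq t\leq\tau$. For any fixed $t_1>0$, Lemma~\ref{lem:pair} gives
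\begin{equation}\label{eq:middle}
|\inner{K(\tau),v_b(\tau)}-\inner{K(t_1),v_b(t_1)}|\leq C_b(\mathrm e^{-\kappa t_1}+\delta)+o(1).
\end{equation}

\emph{Step 2: the choice of $b$.} Sums $b+b_2$ with $\widehat b\in C_c^\infty((0,\infty))$ and $b_2\in C_c^\infty((0,1))$ are dense in $L^2(\R)$. Indeed, a function orthogonal to all of them belongs to a Hardy space and vanishes on an interval, so it is zero \cite[Chapter II]{Garnett}.

Write $b^t(s)=\mathrm e^{\kappa t/2}b(\mathrm e^{\kappa t}s)$. The amplitude $(b_0-b_2)^t\alpha(t)\psi(t)$ is transported by \eqref{eq:in} and stays away from the lens. So \eqref{eq:start}, \eqref{eq:zero} and Lemma~\ref{lem:pair} give
\[
|\inner{K(t_1),(b_0-b_2)^{t_1}V(t_1)\psi(t_1)}|\geq4c_0-o(1).
\]
For fixed $t_1$ we have $\Theta(t_1)\to0$, and hence $\norm{\beta(t_1)-b^{t_1}}=o(1)$. Also $\norm{(1-\chi_0)b^{t_1}}\lesssim_b\mathrm e^{-\kappa t_1}$. Therefore
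\[
|\inner{K(t_1),v_b(t_1)}|\geq4c_0-C\norm{b_0-b_2-b}-C_b\mathrm e^{-\kappa t_1}-o(1),
\]
where $C$ does not depend on $b$, $b_2$ or $t_1$. We choose first $b$ and $b_2$, then $t_1$ large and $\delta$ small. By \eqref{eq:middle} we obtain $|\inner{K(\tau),v_b(\tau)}|\geq2c_0$ for large $\Lambda$. We also take $\delta$ so small that $(\delta/\kappa)\supp\widehat b\subset(0,\frac14)$.

\emph{Step 3: the outgoing profile.} The kernel of the free Schr\"odinger group and Plancherel's theorem give
\[
\mathrm e^{-i\Theta D^2}b(s)=(4\pi i\Theta)^{-1/2}\mathrm e^{is^2/(4\Theta)}\,\widehat b\Bigl(\frac s{2\Theta}\Bigr)+\mathcal O_{L^2}(1/\Theta).
\]
Now $\Theta(\tau)\asymp\Lambda$ and $\mathrm e^{2\kappa\tau}/(4\Theta(\tau))=\kappa\mu+\mathcal O(1/\Lambda)$. With $\varpi=\mathrm e^{\kappa\tau}/(2\Theta(\tau))$, which lies in the stated interval, \eqref{eq:beta} becomes
\[
\beta(\tau,s)=(2\pi i)^{-1/2}\mathrm e^{i\kappa\mu s^2}\varpi^{1/2}\,\widehat b(\varpi s)+\mathcal O_{L^2}(1/\Lambda).
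\]
Since $\varphi_+=\varphi_-+\kappa s^2$ for $|s|\leq1$, the proposition follows.
\end{proof}

\subsection{Spreading in the parabolic trap}

Let $A(t)$ be the transport of $A_0$ by \eqref{eq:out}, and let $v(t)$ be the sum over images of $\mathrm e^{i\mu\varphi_+}A(t)$. The support stays in $\{0<s<\omega\}$, where $g=g_0$. The vector field has bounded derivatives there, so $\norm{A(t)}_{C^2}\lesssim\Lambda^{1/4}\mathrm e^{Ct}$. Put $T=\delta'\tau$, with a fixed $\delta'>0$ so small that $\mathrm e^{2CT}\leq\Lambda^{1/4}$. By Lemma~\ref{lem:pair} and Proposition~\ref{prop:release}, for large $\Lambda$,
\begin{equation}\label{eq:persist}
|\inner{K(\tau+t),v(t)}|\geq c_0\quad\text{for }T\leq t\leq2T .
\end{equation}
Implicit constants may now depend on $b$, $\delta$ and $\delta'$.

We describe $A(t)$ for these $t$. The orbits start in a compact subset of $\{0<s<\frac14\}$ which is independent of $\mu$ and $\Lambda$. They reach $s=\frac32$ in bounded time, and after that $u$ is constant and $\frac{\mathrm d}{\mathrm dt}\cot\frac{\omega-s}2=\kappa$. Hence
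\[
\omega-s=\frac2{\kappa t}+\mathcal O(\tau^{-2}),\qquad |\tilde z'|=\frac{\tau+t}{\sqrt2}+\mathcal O(1),\qquad\tilde z_3=\frac{\tau+t}{\sqrt2}+\mathcal O(1).
\]
Let $O_s$ be the rotation of $\R^2$ by the angle $s$. On $\supp A(t)$ we then have $s\in[1,3]$ and
\begin{equation}\label{eq:rect}
O_{-s}\tilde z'\in p_t+[-C,C]\times\Bigl[-\frac C\tau,\frac C\tau\Bigr],\qquad p_t=\frac{\tau+t}{\sqrt2}\Bigl(1,\frac2{\kappa t}\Bigr).
\end{equation}
In particular, only $\mathcal O(1)$ images of $\supp A(t)$ overlap at any point.

The map $(s,\tilde z)\mapsto(s(t),\tilde z(t))$ is triangular. Its $\tilde z$-part has Jacobian $\asymp1$. Its $s$-derivative is the ratio of the final to the initial value of $F\cdot\e(\omega)$, which is $\asymp\tau^{-2}$. The variable $u$ follows $Y$ for a bounded time that does not depend on $u$. Together with \eqref{eq:ampl}, this gives
\begin{equation}\label{eq:height}
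|A(t,s,\tilde z,u)|^2\lesssim\tau\,|\psi(\tau+t_*,u)|^2,\qquad t_*=t_*(t,s,\tilde z)=\mathcal O(1).
\end{equation}

Let $\mathcal R_t$ be the set of $(s,z')\in[1,3]\times(\R/2\pi\Z)^2$ that have a lift satisfying \eqref{eq:rect}. It does not depend on $\mu$, and $|\mathcal R_t|\lesssim1/\tau$.

\begin{lemma}[Time-averaged density]\label{lem:spread}
The function $\bar\rho=\frac1T\int_T^{2T}\tau\one_{\mathcal R_t}\dd t$ satisfies $\int\bar\rho^{\,2}\dd s\dd z'\lesssim1$.
\end{lemma}

\begin{proof}
For fixed $s$, the slices of $\mathcal R_{t_1}$ and $\mathcal R_{t_2}$ have area $\mathcal O(1/\tau)$. They meet only if some $m\in2\pi\Z^2$ satisfies
\[
O_{-s}m\in p_{t_1}-p_{t_2}+[-2C,2C]\times[-2C/\tau,2C/\tau].
\]
The second component of $p_{t_1}-p_{t_2}$ is bounded. Suppose that $d=|t_1-t_2|$ exceeds a large constant. Then $|m|=d/\sqrt2+\mathcal O(1)$, which leaves $\mathcal O(d)$ choices of $m$. For each of them, $|m|\sin(\arg m-s)$ must lie in a bounded interval of length $4C/\tau$. This confines $s$ to a set of measure $\mathcal O(1/(d\tau))$. Thus $|\mathcal R_{t_1}\cap\mathcal R_{t_2}|\lesssim\tau^{-2}$. For bounded $d$ we use the bound $\mathcal O(1/\tau)$. Integrating over $t_1$ and $t_2$ gives $\int\bar\rho^{\,2}\lesssim1+\tau/T\lesssim1$.
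\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
For each large integer $j$, define $\Lambda=\Lambda_j$ by $a\tau=j$. Apply Lemma~\ref{lem:circle} with $\eta$, $\epsilon_1$ and $j_0$, where $\eta$ and $\epsilon_1$ are chosen below and $j_0$ is so large that the preceding estimates hold for $j\geq j_0$. It provides a set $E\subset\T$, weights $\nu_j$ and functions $\varrho_j$. The constants below do not depend on $\eta$, $\epsilon_1$ or $j$.

Let $\widehat E\subset Z$ be the set of points represented by $0\leq\varsigma<1$, $\theta\in E$. Splitting the initial amplitude as $\psi=\one_{\widehat E}\psi+(1-\one_{\widehat E})\psi$ gives a splitting $v=v'+v''$. Since the overlaps are bounded, $\norm{v''(t)}^2\lesssim|Z\setminus\widehat E|\lesssim\eta$. We fix $\eta$ so small that \eqref{eq:persist} holds for $v'$ with $c_0/2$ in place of $c_0$.

By \eqref{eq:height}, the variable $u$ has followed $Y$ for a total time $j+\mathcal O(1)$. Let $\widehat\varrho_j(u)$ be the sum of $\varrho_j(\theta)$ over the representatives $(\varsigma,\theta)$ of $u$ with $|\varsigma|\leq C$, where $C$ is a large constant. Then, for all $\mu\in[\Lambda_j,2\Lambda_j]$,
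\[
|v'(t)|\lesssim m_t:=\bigl(\tau\one_{\mathcal R_t}(s,z')\,\widehat\varrho_j(u)\bigr)^{1/2}.
\]
After the time shift by $t_0+\tau$, this gives the first inequality of the theorem with $I=t_0+\tau+[T,2T]$.

By Lemma~\ref{lem:circle},
\[
\int_Z\widehat\varrho_j\lesssim1,\qquad|\{\widehat\varrho_j\neq0\}|\lesssim\frac{\epsilon_1}j,\qquad\sum_j\nu_j\widehat\varrho_j\lesssim\frac1\eta .
\]
The Cauchy--Schwarz inequality yields $\int m_t\lesssim\tau^{1/2}|\mathcal R_t|(\epsilon_1/j)^{1/2}\lesssim\sqrt{\epsilon_1}/\tau$. Since $\tau\asymp\log\Lambda$, the second inequality holds if $\epsilon_1$ is small.

Finally, let $\bar\rho_j$ be the function of Lemma~\ref{lem:spread} for $\Lambda_j$. Then $\frac1T\int_T^{2T}m_t^2\dd t=\bar\rho_j\widehat\varrho_j$, and the two factors depend on different variables. Therefore
\[
\sum_j\nu_j\int_B\bar\rho_j\widehat\varrho_j\leq\Bigl(\sum_j\nu_j\int_M\bar\rho_j^{\,2}\widehat\varrho_j\Bigr)^{1/2}\Bigl(\int_B\sum_j\nu_j\widehat\varrho_j\Bigr)^{1/2}\lesssim\Bigl(\frac{|B|}\eta\Bigr)^{1/2}.
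\]
As $\eta$ is fixed and $\sum\nu_j=1$, some $j$ with $\nu_j>0$ satisfies the third inequality.
\end{proof}

\section{Averages of the spectral function}\label{sec:averages}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\rho$ be an even Schwartz function with $0\leq\widehat\rho\leq1$, $\widehat\rho=1$ on $[-\frac12,\frac12]$ and $\supp\widehat\rho\subset(-1,1)$. Let $S^T_\lambda$ be the convolution in $\lambda$ of $S_\lambda(x,y)$ with $T\rho(T\,\cdot)$, and put $\widetilde S^T_\lambda=\lambda^{-(n-1)/2}S^T_\lambda$. We treat the long and the short times separately.

\begin{lemma}[$L^2$ estimate for long times]\label{lem:long}
For $T\geq1$, $\Lambda=1/h\geq1$ and all $y$,
\[
\frac1\Lambda\int_\Lambda^{2\Lambda}|\widetilde S_\lambda-\widetilde S_\lambda^T|^2\dd\lambda\lesssim\int_{T/2}^\infty|U_h(t,y)|^2\frac{\mathrm dt}{t^2}+\frac1\Lambda .
\]
\end{lemma}

\begin{proof}
We have $S_\lambda-S^T_\lambda=\sum_jr(T(\lambda-\lambda_j))e_j(x)e_j(y)$, where $r(s)=\one_{s\geq0}-\int_{-\infty}^s\rho$ decays rapidly. For $\lambda\in[\Lambda,2\Lambda]$, inserting the factor $\chi(h\lambda_j)$ changes this sum by $\mathcal O(\Lambda^{-\infty})$, by \eqref{eq:weyl}. The Fourier transform in $\lambda$ of the resulting sum is
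\[
\Lambda^{n/2}\,\frac{1-\widehat\rho(t/T)}{it}\,U_h(t,y).
\]
Since $|U_h(-t,y)|=|U_h(t,y)|$, Plancherel's theorem gives the claim.
\end{proof}

Set $\Sigma_T(y)=\sum_{\ell_\gamma\geq T}\ell_\gamma^{-2}J_\gamma^{-1}$. By the area formula, $\int_M\Sigma_T=|S^{n-1}|/T$. So for almost every $y$ we have $\Sigma_1(y)<\infty$, and $\Sigma_T(y)\to0$ as $T\to\infty$. Two distinct geodesics ending at a regular value of $\exp_x$ with the same length arrive in different directions. Such coincidences therefore occur on a countable union of hypersurfaces. From now on $y\neq x$ is a regular value with $\Sigma_1(y)<\infty$ and with pairwise distinct lengths $\ell_\gamma$.

\begin{lemma}[Short times]\label{lem:short}
For such $y$ and fixed $T\geq2$,
\[
\limsup_{\Lambda\to\infty}\frac1\Lambda\int_\Lambda^{2\Lambda}|\widetilde S^T_\lambda-Q_T(\lambda)|^2\dd\lambda\lesssim\Sigma_{T/2}(y).
\]
\end{lemma}

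\begin{proof}
Fix $0<T'<d(x,y)$. The derivative of $S^{T'}_\lambda$ decays rapidly, so $S^{T'}_\lambda=\mathcal O(1)$. Moreover $S^T_\lambda-S^{T'}_\lambda=\phi(\lambda-P)(x,y)$ with $\widehat\phi(t)=(\widehat\rho(t/T)-\widehat\rho(t/T'))/(it)$. By \eqref{eq:parametrix}, $\widetilde S^T_\lambda$ equals, up to $o(1)$, the sum $Q_T$ with its terms multiplied by $\widehat\rho(\ell_\gamma/T)$. The frequencies are distinct, and the multiplier is $1$ for $\ell_\gamma\leq T/2$. Parseval's identity completes the proof.
\end{proof}

For large $k$, define $T_k$ by $D(T_k)=2^{\epsilon_0k}$, and put
\[
E_k(y)=\int_{T_k/2}^\infty|U_{2^{-k}}(t,y)|^2\frac{\mathrm dt}{t^2},\qquad\text{so that}\qquad\int_ME_k\lesssim\frac1{T_k}.
\]
Fix an integer $T\geq4$. Apply Theorem~\ref{thm:density} with $h=2^{-k}$ and a weight $0\leq w\leq t^{-2}$ that is supported in $(T/4,T_k)$ and equals $t^{-2}$ on $[T/2,T_k/2]$. The measures of the exceptional sets are summable in $k$. By the Borel--Cantelli lemma and Lemmas~\ref{lem:long} and \ref{lem:short}, for almost every $y$ and all integers $T\geq4$,
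\begin{equation}\label{eq:dyadic}
2^{-k}\int_{2^k}^{2^{k+1}}|\widetilde S_\lambda-Q_T|^2\dd\lambda\lesssim\Sigma_{T/4}(y)+E_k(y)+o(1)\quad\text{as }k\to\infty .
\end{equation}
It suffices to consider integer $T$, because $Q_T-Q_{\lfloor T\rfloor}$ has mean square $\mathcal O(\Sigma_{\lfloor T\rfloor}(y))$.

Since $D(T)\lesssim\mathrm e^{CT}$, we always have $T_k\gtrsim k$. Integrating over $M$, we see that
\[
\sum_k\frac{E_k(y)}{(\log k)^{1+\epsilon}}<\infty\quad\text{for almost every $y$ and every $\epsilon>0$.}
\]
Hence $E_k(y)=o((\log k)^{1+\epsilon})$, and summing \eqref{eq:dyadic} over $2^k\leq\Lambda$ gives (ii). It also follows that $k^{-1}\sum_{k'\leq k}E_{k'}(y)\to0$. Averaging \eqref{eq:dyadic} over $k$, we obtain
\[
\norm{\widetilde S(x,y)-Q_T}_{\log}^2\lesssim\Sigma_{T/4}(y)\to0\quad\text{as }T\to\infty .
\]
The logarithmic mean of $|Q_T|^2$ is $2(2\pi)^{-n-1}\sum_{\ell_\gamma\leq T}\ell_\gamma^{-2}J_\gamma^{-1}$, so (i) follows from the triangle inequality.

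Under the hypothesis of (iii) we have $T_k\gtrsim k(\log k)^{1+\delta}$. Then $\sum_kE_k$ is integrable, and $E_k(y)\to0$ almost everywhere. Now \eqref{eq:dyadic} gives $\norm{\widetilde S(x,y)-Q_T}^2_{B^2}\lesssim\Sigma_{T/4}(y)$, which proves (iii). \qed

\subsection{Proof of Theorem~\ref{thm:counter}}

Take the metric and the point $x$ of Theorem~\ref{thm:conc}. Suppose that $\norm{\widetilde S(x,y)}_{B^1}<\infty$ for almost every $y$. Then the sets
\[
G_L=\Bigl\{y:\ \int_0^\Lambda|S_\lambda(x,y)|\dd\lambda\leq L\Lambda^{\frac{n+1}2}\ \text{ for all }\Lambda\geq1\Bigr\}
\]
satisfy $|M\setminus G_L|\to0$ as $L\to\infty$. Write \eqref{eq:K} as a Stieltjes integral against $\mathrm dS_\lambda(x,y)$ and integrate by parts. This gives
\[
|K_\mu(t,y)|\lesssim(1+|t|)\,\mu^{-\frac{n-1}2}\int_0^\infty\frac{|S_\lambda(x,y)|}{(1+|\lambda-\mu|)^{n+2}}\dd\lambda .
\]
Consequently, for $y\in G_L$ and $0<t<C\log\Lambda$,
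\begin{equation}\label{eq:ongood}
\frac1\Lambda\int_\Lambda^{2\Lambda}|K_\mu(t,y)|\dd\mu\lesssim L\log\Lambda .
\end{equation}

We apply Theorem~\ref{thm:conc} with $B=M\setminus G_L$. Since $\norm{K_\mu(t)}\lesssim1$, its first inequality implies
\[
c\leq C\Bigl(\int_Bm_t^2\Bigr)^{1/2}+\int_{G_L}|K_\mu(t)|\,m_t .
\]
Average over $\mu\in[\Lambda,2\Lambda]$ and $t\in I$. Using \eqref{eq:ongood} and the other two inequalities of Theorem~\ref{thm:conc}, we arrive at
\[
c\leq C\bigl(|M\setminus G_L|^{1/4}+L\epsilon\bigr),
\]
with $C$ independent of $L$ and $\epsilon$. This is false if we take first $L$ large and then $\epsilon$ small. \qed

\appendix

\section{A concentrating circle diffeomorphism}\label{app:circle}

\begin{lemma}[Concentration on moving sets]\label{lem:circle}
There is a smooth orientation preserving diffeomorphism $f$ of $\T$ with the following property. For all rational $\eta,\epsilon\in(0,\frac1{10})$ and all $j_0\in\mathbb N$, there are a closed set $E\subset\T$ and a finitely supported probability vector $(\nu_j)_{j\geq j_0}$ such that, with $\varrho_j=\one_{f^j(E)}(f^{-j})'$,
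\[
|\T\setminus E|<10\eta,\qquad|f^j(E)|<\frac\epsilon j\ \text{ whenever }\nu_j>0,\qquad\sup_\T\sum_j\nu_j\varrho_j<\frac8\eta .
\]
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the $C^\infty$ closure of the set of smooth conjugates of rotations $R_\alpha$. It is a Baire space. For fixed $(\eta,\epsilon,j_0)$ the property is open in $\mathcal A$. Indeed, for fixed $E$ and $\nu$, the quantity $|f^j(E)|$ is continuous in $f$, and the supremum is upper semicontinuous because $E$ is closed. By Baire's theorem, it suffices to approximate each map $HR_{p/q}H^{-1}$ by elements of $\mathcal A$ that have the property.

\emph{A slow flow.} Let $\chi$ be a smooth $1$-periodic function with $0\leq\chi\leq1$, equal to $1$ near $E_0=[5\eta-1,0]$ and to $0$ on $[\eta,4\eta]$. For large parameters $L\geq q$, $A>4L/\epsilon$ and $L_1\geq L$, chosen in this order, set
\[
v(\theta)=\frac{\chi(\theta)}L+(1-\chi(\theta))\frac{\mathrm e^{-A\theta}}{L_1}\quad\text{on the cell }[5\eta-1,5\eta].
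\]
This extends to a smooth, positive, periodic function. It is as small as we wish in $C^\infty$ if $L$ is large and $L_1$ is large in terms of $L$ and $A$.

Let $t(\theta)=\int_0^\theta1/v$ be the travel time of the flow $\dot\theta=v(\theta)$. On $[0,4\eta]$ we have $v\geq\mathrm e^{-A\theta}/L_1$, with equality on $[\eta,4\eta]$. Hence, for large $A$,
\begin{equation}\label{eq:travel}
\frac1{2Av(\theta)}\leq t(\theta)\leq\frac1{Av(\theta)}\quad\text{on }[2\eta,4\eta].
\end{equation}
Let $\mathcal J$ be the set of multiples of $q$ in $[2t(2\eta),t(4\eta)]$. For large $L_1$ we have $t(2\eta)\geq\max\{L,j_0\}$. Since $t(4\eta)/t(2\eta)\geq\mathrm e^{2A\eta}/2$, the sum $\Sigma=\sum_{j\in\mathcal J}1/j$ is at least $A\eta/q$ for large $A$. Put $\nu_j=1/(j\Sigma)$ for $j\in\mathcal J$.

At time $j\in\mathcal J$, the image of $E_0$ lies in $\{j-L\leq t(\theta)\leq j\}\subset[2\eta,4\eta]$. There $1/(2Aj)\leq v\leq2/(Aj)$, by \eqref{eq:travel}. So the image has length at most $2L/(Aj)<\epsilon/(2j)$. On it, the push-forward of Lebesgue measure has density $1/(Lv)\leq2Aj/L$. Each point lies in the image for at most $2L/q$ values of $j\in\mathcal J$. The $\nu$-average of these densities is therefore at most
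\[
\frac{2L}q\cdot\frac{2A}L\cdot\frac q{A\eta}=\frac4\eta .
\]

\emph{Conjugation.} Before choosing $L$, fix a multiple $N$ of $q$ so large that $H'$ varies by a factor less than $2$ on each interval of length $1/N$. Let $\Phi$ be the time-one map of the vector field $v(N\theta)/N$, and put $f=HR_{p/q}\Phi H^{-1}$. Both $\Phi$ and $R_{p/q}$ are rotations in the travel time coordinate of this field, so $f\in\mathcal A$. Moreover $f$ is as close to $HR_{p/q}H^{-1}$ as we wish.

Let $E=H(\{\theta:N\theta\in E_0+\Z\})$. For $j\in\mathcal J$ we have $f^j=H\Phi^jH^{-1}$, and $\Phi^j$ keeps each rescaled copy of $E_0$ inside its own cell. Conjugation by $H$ thus changes the relative lengths and the densities computed above by a factor less than $2$. This gives the three inequalities.
\end{proof}

\section{Standard facts on the wave kernel}\label{app:wave}

We first recall H\"ormander's bound \cite{Hormander}. Uniformly in $x\in M$ and $\lambda\geq0$,
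\begin{equation}\label{eq:weyl}
\sum_{|\lambda_j-\lambda|\leq1}|e_j(x)|^2\lesssim(1+\lambda)^{n-1}.
\end{equation}

Next, let $\widehat\phi\in C_c^\infty(\R)$ and $y\neq x$. Assume that $J_\gamma\neq0$ for every geodesic from $x$ to $y$ with $\ell_\gamma$ or $-\ell_\gamma$ in $\supp\widehat\phi$. The representation of $\mathrm e^{-itP}$ as a Fourier integral operator \cite{DG,SV} gives, as $\lambda\to\infty$ and locally uniformly in $y$,
\begin{equation}\label{eq:parametrix}
\phi(\lambda-P)(x,y)=\frac{\lambda^{\frac{n-1}2}}{(2\pi)^{\frac{n+1}2}}\sum_{\gamma}\sum_\pm\frac{\widehat\phi(\pm\ell_\gamma)}{\sqrt{J_\gamma}}\,\mathrm e^{\pm i(\lambda\ell_\gamma-\vartheta_\gamma)}+\mathcal O\bigl(\lambda^{\frac{n-3}2}\bigr).
\end{equation}
If there is no such geodesic, the left side is $\mathcal O(|\lambda|^{-\infty})$.

Finally, let $\Op$ be a semiclassical quantization on $M$ \cite[Chapter 14]{Zworski}. For $\chi\in C_c^\infty((0,\infty))$, the operator $\chi(hP)$ is pseudodifferential with principal symbol $\chi(|\xi|)$. For $b$ supported in a fixed compact subset of $T^*M\setminus0$, the symbol calculus gives
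\begin{equation}\label{eq:commutator}
i[P,\Op(b)]=\Op\bigl(\partial_t|_{t=0}\,b\circ G^t\bigr)+\mathcal O_{L^2\to L^2}\bigl(h\norm b_{C^N}\bigr),
\end{equation}
where $N$ depends only on $n$. Applied to $U_h(0)=h^{n/2}\chi(hP)\delta_x$, it gives
\begin{equation}\label{eq:delta}
\begin{gathered}
\inner{\Op(b)U_h(0),U_h(0)}=\frac1{(2\pi)^n}\int_{T_x^*M}b(x,\xi)\chi(|\xi|)^2\dd\xi+\mathcal O\bigl(h\norm b_{C^N}\bigr),\\
\norm{\Op(b)U_h(0)}\lesssim h\norm b_{C^N}\quad\text{if }b=0\text{ on }T_x^*M .
\end{gathered}
\end{equation}

\end{document}
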